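\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GOE}{\mathsf{GOE}}
\newcommand{\BPC}{\mathsf{BPC}}
\newcommand{\Par}{\mathsf{P}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\bA}{\bm A}
\newcommand{\bD}{\bm D}
\newcommand{\bM}{\bm M}
\newcommand{\bO}{\bm O}
\newcommand{\bP}{\bm P}
\newcommand{\bW}{\bm W}
\newcommand{\bZ}{\bm Z}
\newcommand{\bDel}{\bm \Delta}
\newcommand{\be}{\bm e}
\newcommand{\bg}{\bm g}
\newcommand{\bmm}{\bm m}
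\newcommand{\bv}{\bm v}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\bz}{\bm z}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sY}{\mathcal{Y}}
\renewcommand{\epsilon}{\varepsilon}

\title{Hardness of certifying the Sherrington-Kirkpatrick ground state and free energy from planted cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Bandeira, Kunisky, and Wein (2020) gave evidence that no efficient algorithm can certify a tight upper bound on the ground state energy of the Sherrington-Kirkpatrick model, and Kunisky (2024) applied their ideas to free energies.
These arguments assume that it is hard to detect a hypercube vector near a random subspace, a conjecture that is not known to follow from any standard assumption.
We show that the impossibility of tight certification already follows from the bipartite planted clique conjecture.
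Under that conjecture, at zero temperature and at every temperature below the critical one, every polynomial-time certification algorithm misses the Parisi value by a positive constant.
Namely, we give a reduction that maps a random bipartite graph exactly to the Gaussian orthogonal ensemble, and maps a graph with a planted biclique to a matrix whose free energy per spin is larger by a constant.
The reduction uses the marginal stability of the spin glass phase, which allows an arbitrarily weak planted signal to raise the free energy.
\end{abstract}

\section{Introduction}

We study the problem of proving upper bounds on the free energy of an Ising model.
For $\bW \in \RR^{n\times n}_{\mathrm{sym}}$ and an inverse temperature $\eta > 0$, let
\begin{equation}
H(\bx) := \frac{\bx^\top \bW \bx}{2n}, \qquad
F_\eta(\bW) := \frac{1}{\eta n}\log \sum_{\bx\in\{\pm1\}^n} e^{\eta n H(\bx)}, \qquad
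F_\infty(\bW) := \max_{\bx\in\{\pm1\}^n} H(\bx).
\end{equation}
The Sherrington-Kirkpatrick (SK) model takes $\bW\sim\GOE(n)$, whose entries on and above the diagonal are independent, with $W_{ij}\sim\sN(0,1/n)$ for $i<j$ and $W_{ii}\sim \sN(0,2/n)$.
In this model $F_\eta(\bW)$ converges in probability to a constant $\Par_\eta$ given by the Parisi formula \cite{Tal06,AC17}, with $\Par_\infty\approx 0.763$.
The spin glass phase is $\eta>1$.

There is an efficient way to prove that the ground state energy is \emph{at least} $\Par_\infty-\epsilon$.
Montanari's algorithm \cite{Mon19} finds a vector attaining this value, under a hypothesis that has recently been established \cite{Che26,Ope26}.
Proofs in the other direction are the following objects.

\begin{definition}
A \emph{certifier} for $F_\eta$ is an algorithm whose output on every $\bW\in\RR^{n\times n}_{\mathrm{sym}}$ is at least $F_\eta(\bW)$.
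It \emph{certifies the value $B$} if its output on $\bW\sim\GOE(n)$ is at most $B+o(1)$ with high probability.
\end{definition}

\noindent
Every convex relaxation gives a certifier.
The bound $F_\infty(\bW)\le\lambda_{\max}(\bW)/2$ certifies the value $1$, and no polynomial-time certifier is known to do better.
Bandeira, Kunisky, and Wein \cite{BKW20} showed that none does, provided that detection is hard in a \emph{negatively-spiked} Wishart model.
Kunisky \cite{Kun24} used the same assumption to give lower bounds for general-purpose Ising sampling and free energy approximation.
He also recorded an argument of Montanari showing that it obstructs certification of the SK free energy.

This assumption is close to the conclusions drawn from it.
It says that a hypercube vector can be hidden near a random subspace, while the certification problem asks for a proof that no hypercube vector lies near the top eigenspace of $\bW$.
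The evidence for it consists of lower bounds against restricted classes of algorithms.
For Kunisky's worst-case problems it has since been replaced by $\mathsf{NP}\ne\mathsf{RP}$ \cite{GKK24}.
For SK certification, which is an average-case problem, we know of no previous derivation of any gap from a standard assumption.
We derive one from the following version of the planted clique conjecture.

\begin{definition}[Bipartite planted clique]
We define two laws on $\{\pm1\}^{N\times d}$.
Under $\QQ$ the matrix is uniformly random.
Under $\PP$ it is drawn from $\QQ$, and then a uniformly random $k_1\times k_2$ submatrix is set to $+1$.
We write $\BPC(N,\lambda,\kappa)$ for this pair when $d=\lfloor\lambda N\rfloor$, $k_1=\lfloor\kappa\sqrt N\rfloor$, and $k_2=\lfloor\kappa\sqrt d\rfloor$.
\end{definition}

\begin{conjecture}[Bipartite planted clique conjecture \cite{BB20}]\label{conj:bpc}
Suppose that $N$ and $d$ are polynomially related, $k_1=o(\sqrt N)$, and $k_2=o(\sqrt d)$.
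Then no polynomial-time algorithm distinguishes $\PP$ from $\QQ$ with high probability.
\end{conjecture}

\noindent
Throughout, including in this conjecture, algorithms may be randomized and non-uniform.

\subsection{Main Results}

Our main result is an unconditional reduction.

\begin{theorem}\label{thm:planting}
For every $\eta\in(1,\infty]$ and $\kappa\in(0,1)$, there are $\lambda,\epsilon>0$ and an algorithm running in time $O(N^4)$ that maps an instance of $\BPC(N,\lambda,\kappa)$ to a matrix $\bW\in\RR^{n\times n}_{\mathrm{sym}}$, with $n=\Theta(N)$, such that:
\begin{enumerate}
\item Under $\QQ$, the law of $\bW$ is exactly $\GOE(n)$.
\item Under $\PP$, with high probability $F_\eta(\bW)\ge \Par_\eta+\epsilon$.
\end{enumerate}
\end{theorem}

\noindent
The biclique may be smaller than the spectral threshold by any constant factor, and it still changes the extensive part of the free energy.
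Hardness of certification follows.

\begin{theorem}\label{thm:cert}
Assume Conjecture~\ref{conj:bpc}.
For every $\eta\in(1,\infty]$ and $C>0$, there is $\epsilon>0$ such that no certifier for $F_\eta$ running in time $O(n^C)$ certifies the value $\Par_\eta+\epsilon$.
In particular, no polynomial-time algorithm certifies the Parisi value of the SK ground state energy, or of the SK free energy at any $\eta>1$.
\end{theorem}

The same proof gives a single $\epsilon$ for all polynomial running times, under a weak form of the conjectured hardness of sparse principal component analysis with a \emph{positive} spike.
In the spiked Wishart model with prior $\varrho$, we are given $\lfloor\lambda N\rfloor$ independent samples in $\RR^N$.
They are drawn either from $\sN(\bm 0,\bm I)$, or from $\sN(\bm 0,\bm I+\frac{\beta}{N}\bx\bx^\top)$ where $\bx\sim\varrho^{\otimes N}$.
Detection is conjectured to be hard whenever $\beta<1/\sqrt\lambda$ \cite{BKW20}.
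We need hardness only at some fixed fraction of this threshold.

\begin{theorem}\label{thm:uniform}
Suppose there is $\kappa\in(0,1)$ such that, for every $\lambda\in(0,1)$ and every bounded prior $\varrho$ with mean zero and variance one, no polynomial-time algorithm distinguishes these two cases with high probability when $\beta=\kappa/\sqrt\lambda$.
Then for every $\eta\in(1,\infty]$ there is $\epsilon>0$ such that no polynomial-time certifier for $F_\eta$ certifies the value $\Par_\eta+\epsilon$.
\end{theorem}

The gaps that we obtain are small, and we do not compute them.
We do not show that the spectral bound is optimal, and we do not prove the conjecture on the negatively-spiked model.
Our result is that a certification gap exists independently of that conjecture.

\subsection{Related Work}

\paragraph{Lower bounds for SK certification}
Besides the low-degree evidence of \cite{BKW20}, lower bounds matching the spectral certificate are known for the sum-of-squares hierarchy at degree four \cite{KB21,MRX20} and at polynomially large degree \cite{GJJPR20}.
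These give the optimal constant for one family of algorithms, whereas ours give a small constant for all algorithms.
Convex relaxations of the free energy are studied in \cite{JKR19}.
From \cite{BKW20} we take the idea of planting quietly by rotating an eigenspace.
They rotate the top eigenspace of $\bW$ onto a hypercube vector.
We slightly tilt the top eigenspace of a Hessian that arises partway through an optimization algorithm.

\paragraph{Reductions from planted clique}
Planted clique is known to imply hardness of sparse principal component analysis \cite{BR13}, of certifying the restricted isometry property \cite{WBP16}, and of refuting dense subgraphs \cite{BJ23}.
In those problems the object sought is itself sparse.
Brennan and Bresler \cite{BB20} formulated Conjecture~\ref{conj:bpc}, and used block rotations built from finite geometries to turn cliques into dense imbalanced signals.
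Our Lemma~\ref{lem:sources} is a simple instance of that idea.

\paragraph{Optimization and full replica symmetry breaking}
Lemma~\ref{lem:walk} is a version of the incremental algorithms of Subag \cite{Sub21}, Montanari \cite{Mon19}, and El Alaoui, Montanari, and Sellke \cite{EMS21}.
The function $V$ below is, up to a constant, the value function of the control problem in \cite{EMS21}.
Its Hessian and the associated free convolution are used algorithmically by Jekel, Sandhu, and Shi \cite{JSS25}.
The use of many orthogonal attempts to get bounds that hold for all starting points comes from Chen, Panchenko, and Subag \cite{CPS23}.
We rely on the recent proofs of full replica symmetry breaking by Lopatto \cite{Lop26} at positive temperature, and by Chen \cite{Che26} at zero temperature (see also \cite{Ope26}).
The new step is to show that an optimal algorithm would gain energy from a slightly skewed increment, and that a planted biclique can supply one.

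\section{Notation}

The notation $o(1)$ refers to $n\to\infty$ with all other parameters fixed, unless another limit is indicated.
For $\bmm\in[-1,1]^n$, we write $\mu_{\bmm}$ for the empirical distribution of its entries.
Distances between laws are Wasserstein distances.
We write $\bP_U$ for the orthogonal projection to a subspace $U$, and $\bP_U^\perp=\bm I-\bP_U$.
As is customary, algorithms perform linear algebra over $\RR$ and sample Gaussians exactly.

We say that $\bW\sim\GOE(n)$ has been \emph{revealed} on $U$ if, given what we have observed, the matrix $\bW_U:=\bW-\bP_U^\perp\bW\bP_U^\perp$ is known, and $\bW=\bW_U+\bP_U^\perp\bW'\bP_U^\perp$ for an independent $\bW'\sim\GOE(n)$.

\section{Preliminaries}

Fix $\eta\in(1,\infty]$ for the rest of the paper.

\subsection{The Parisi diffusion}

For a nondecreasing integrable function $\zeta:[0,1)\to[0,\eta]$, let $\Phi_\zeta$ solve
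\begin{equation}
\partial_t\Phi+\tfrac12\big(\Phi_{xx}+\zeta(t)\Phi_x^2\big)=0,\qquad \Phi(1,x)=\eta^{-1}\log(2\cosh \eta x),
\end{equation}
where the terminal condition is $|x|$ if $\eta=\infty$.
The Parisi formula is
\begin{equation}
\Par_\eta=\min_\zeta\left\{\Phi_\zeta(0,0)-\frac12\int_0^1t\zeta(t)\,dt\right\}.
\end{equation}
We use the following standard properties \cite{AC15a,CHL18,EMS21}.
The function $\Phi_\zeta(t,\cdot)$ is even, convex, and within a constant of $|x|$.
For $T<1$, its $x$-derivatives of every positive order are bounded and uniformly continuous on $[0,T]\times\RR$.
If $\eta<\infty$, these derivatives depend continuously on $\zeta\in L^1$, uniformly in $(t,x)$.
If $\eta=\infty$, then $\Phi_\zeta(t,x)\to|x|$ uniformly as $t\to1$.
Set
\begin{equation}
\Lambda_\zeta(t,a):=\inf_{x\in\RR}\{\Phi_\zeta(t,x)-ax\},\qquad a\in[-1,1].
\end{equation}

From now on $\zeta$ is the minimizer, and we drop it from the notation.
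Define
\begin{equation}
dX_t=\zeta(t)\Phi_x(t,X_t)\,dt+dB_t,\quad X_0=0,\qquad M_t:=\Phi_x(t,X_t),\qquad u_t:=\Phi_{xx}(t,X_t).
\end{equation}

\begin{theorem}[\cite{Lop26,Che26}]\label{thm:frsb}
There is $q\in(0,1]$, with $q=1$ if $\eta=\infty$, such that $\zeta$ is strictly increasing on $[0,q)$.
\end{theorem}

\noindent
The first-order conditions for the minimizer \cite{AC15a,CHL18} then give $\EE M_t^2=t$ for all $t<q$.

From any starting point, It\^o's formula gives the following, where $\simeq$ denotes equality up to a martingale:
\begin{equation}\label{eq:ito}
dM_t=u_t\,dB_t,\qquad du_t\simeq-\zeta u_t^2\,dt,\qquad d\Lambda(t,M_t)\simeq-\big(u_t+\tfrac12\zeta M_t^2\big)\,dt.
\end{equation}
Girsanov's theorem and It\^o's formula for $\zeta\Phi$ show that the law of $X$ on $[s,t]$ has density
\begin{equation}\label{eq:girsanov}
\exp\left(\zeta(t)\Phi(t,X_t)-\zeta(s)\Phi(s,X_s)-\int_{(s,t]}\Phi(r,X_r)\,d\zeta(r)\right)
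\end{equation}
with respect to Brownian motion.
Thus $X_t$ has a continuous positive density.
Since $u_t$ is a supermartingale, it follows that $\Phi_{xx}>0$, so $\Phi_x(t,\cdot)$ is a diffeomorphism onto $(-1,1)$.
We may therefore start the process from $M_s=a$, and we write $\EE_{s,a}$ for the resulting expectation.
For $a=\pm1$ we set $M\equiv a$ and $u\equiv0$.

Let $\alpha(t):=\EE u_t$.
By \eqref{eq:ito}, for $t<q$ we have $\EE u_t^2=1$ and $\alpha'=-\zeta$.
Fix $t_0:=q/2$, let $\mu$ be the law of $M_{t_0}$, and let $E_0:=\int_0^{t_0}\alpha(t)\,dt$.
The last identity in \eqref{eq:ito} gives
\begin{equation}\label{eq:split}
\Par_\eta=E_0+\int\Lambda(t_0,a)\,d\mu(a)-\frac12\int_{t_0}^1t\zeta(t)\,dt.
\end{equation}
If $\eta=\infty$, the same identity holds with any $T<1$ in place of $t_0$.
Since then $\Lambda(T,\cdot)\to0$ uniformly as $T\to 1$, we get $\Par_\infty=\int_0^1\alpha(t)\,dt$.

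Finally, define
\begin{equation}
V(t,a):=\Lambda(t,a)-\tfrac12\alpha(t)a^2,\qquad V(a):=V(t_0,a),
\end{equation}
and let $u(a)$ be the value of $u_{t_0}$ when $M_{t_0}=a$.
Then, with $\alpha_0:=\alpha(t_0)$,
\begin{equation}\label{eq:marginal}
V''(a)=-\frac1{u(a)}-\alpha_0,\qquad \int u\,d\mu=\alpha_0,\qquad\int u^2\,d\mu=1.
\end{equation}
The last equation is the marginal stability on which our reduction rests.

\subsection{Lower bounds on the free energy}

For $0\le s<T<1$ and a law $\nu$ on $[-1,1]$, let
\begin{equation}
\sW_{s,T}(\nu):=\int_s^T\left(\int\EE_{s,a}[u_t]\,d\nu(a)\right)\left(\int\EE_{s,a}[u_t^2]\,d\nu(a)\right)^{1/2}dt.
\end{equation}
This is continuous in $\nu$, because $\Phi_{xx}(t,x)\to0$ as $|x|\to\infty$.
When $s=0$, $T=t_0$, and $\nu$ is the point mass at $0$, it equals $E_0$.

\begin{lemma}\label{lem:walk}
Fix $0\le s<T<1$ and $\delta,C>0$.
There are $L\in\mathbb N$ and $c>0$ with the following property.
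Suppose $\bW\sim\GOE(n)$ has been revealed on a subspace $U_0$ of bounded dimension, and $\bmm\in U_0\cap[-1,1]^n$ is known.
By revealing $L$ more dimensions, we can find $\bmm'\in[-1,1]^n$ in the enlarged subspace such that:
\begin{enumerate}
\item The $m_i'$ are conditionally independent, and $m_i'$ has the law of $M_T$ given $M_s=m_i$.
\item For large $n$, with conditional probability at least $1-e^{-cn}$, either $\|\bW\|>C$ or
\[H(\bmm')\ge H(\bmm)+\sW_{s,T}(\mu_{\bmm})-\delta.\]
\end{enumerate}
The constant $c$ does not depend on the bound on $\dim U_0$.
\end{lemma}

\begin{proof}
Split $[s,T]$ into $L$ intervals of length $h$.
We run one copy of the diffusion for each coordinate, the $i$th starting from $M_s=m_i$.
Let $\sqrt h\,\bg_l$ and $\bDel_l$ be the vectors of increments of $B$ and of $M$ over the $l$th interval.

We couple the Brownian motions to $\bW$ as follows.
Draw $\bg_1$ independently.
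Given $\bg_l$, fill in the Brownian paths with independent bridges, which determines $\bDel_l$.
Choose a unit vector $\be_l\perp U_{l-1}$ so that $U_l:=U_{l-1}+\RR\be_l$ contains $\bDel_l$.
Reveal $\bW\be_l$, and set
\begin{equation}
\bg_{l+1}:=\sqrt n\,\bP_{U_l}^\perp\bW\be_l+\bP_{U_l}\bg'_l,
\end{equation}
where $\bg'_l$ is a fresh standard Gaussian vector.
By orthogonal invariance, $\bg_{l+1}$ is standard Gaussian and independent of the past, and $\bW$ is now revealed on $U_l$.
So the diffusions are independent, and $\bmm':=\bmm+\sum_l\bDel_l$ satisfies the first claim.

Fix $\theta\in(0,1)$, and consider the following events, for all $j$ and $l$:
\begin{itemize}
\item $\|\bP_{U_{j-1}}\bDel_j\|\le\theta\sqrt n$ and $|\langle\bW\bmm,\bDel_j\rangle|\le\theta\sqrt n\,\|\bW\bmm\|$;
\item $|\langle\be_l,\bW\be_l\rangle|\le\theta$ and $\|\bg_l\|\le2\sqrt n$;
\item $\|\bDel_l\|^2$ and $\langle\bDel_j,\bg_l\rangle$ are within $\theta n$ of their expectations.
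\end{itemize}
Given the past, $\bDel_j$ has independent centered entries bounded by 2.
The first item therefore follows from Hoeffding's inequality and a net of the unit sphere of $U_{j-1}$, whose size does not grow with $n$.
The others follow from Gaussian tail bounds and Bernstein's inequality.
For large $n$, all of them hold with probability $1-e^{-cn}$, where $c=c(\theta,L)$.

Suppose that they hold and that $\|\bW\|\le C$.
Then $\langle\bW\bmm,\bDel_j\rangle$ and $\langle\bDel_l,\bW\bDel_l\rangle$ are $O(\theta n)$.
For $j>l$ we have $U_l\subseteq U_{j-1}$, so, orienting $\be_l$ along $\bDel_l$,
\begin{equation}
\langle\bDel_j,\bW\bDel_l\rangle=\frac{\|\bDel_l\|}{\sqrt n}\langle\bDel_j,\bg_{l+1}\rangle+O(\theta n).
\end{equation}
Since $\EE\langle\bDel_j,\bg_{l+1}\rangle=0$ for $j>l+1$, we obtain
\begin{equation}\label{eq:riemann}
H(\bmm')-H(\bmm)=\sum_{l=1}^{L-1}\left(\frac{\EE\|\bDel_l\|^2}{n}\right)^{1/2}\frac{\EE\langle\bDel_{l+1},\bg_{l+1}\rangle}{n}+O_{L,C}(\sqrt\theta).
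\end{equation}
By It\^o's isometry, $\EE\Delta_{l,i}^2=\int\EE_{s,m_i}[u_t^2]\,dt$ and $\EE\Delta_{l,i}g_{l,i}=h^{-1/2}\int\EE_{s,m_i}[u_t]\,dt$, where the integrals are over the $l$th interval.
These integrands are equicontinuous in $t$.
Hence the sum in \eqref{eq:riemann} tends to $\sW_{s,T}(\mu_{\bmm})$ as $L\to\infty$, uniformly in $\bmm$.
It remains to choose $L$ large and then $\theta$ small.
\end{proof}

At positive temperature we also use the generalized TAP bound.
For a law $\nu$ on $[-1,1]$ with second moment $q_\nu$, let
\begin{equation}
\sT(\nu,\zeta'):=\int\Lambda_{\zeta'}(q_\nu,a)\,d\nu(a)-\frac12\int_{q_\nu}^1t\zeta'(t)\,dt,\qquad\sT(\nu):=\min_{\zeta'}\sT(\nu,\zeta'),
\end{equation}
where $\zeta'$ ranges over nondecreasing functions $[0,1)\to[0,\eta]$.

\begin{theorem}[\cite{CPS23}]\label{thm:tap}
Let $\eta<\infty$.
The functional $\sT(\nu)$ is continuous.
For any $K,\delta>0$ and large $n$, with probability at least $1-e^{-Kn}$ the matrix $\bW\sim\GOE(n)$ satisfies
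\[F_\eta(\bW)\ge H(\bmm)+\sT(\mu_{\bmm})-\delta\qquad\text{for all }\bmm\in[-1,1]^n.\]
\end{theorem}

The next lemma says that $V$ measures, to first order, what can still be gained from a vector whose entries have a law close to $\mu$.
Let $\sK\subset(-1,1)$ be a compact interval.
We call $\mu'$ a \emph{$(\sK,h)$-perturbation} if it is the law of $a+Z$, where $a\sim\mu$, $\EE[Z\mid a]=0$, $\EE Z^2\le h$, and $Z=0$ unless both $a$ and $a+Z$ lie in $\sK$.
By Taylor's theorem, in this case
\begin{equation}\label{eq:perturb}
\left|\int f\,d(\mu'-\mu)\right|\le\frac h2\sup_{\sK}|f''|.
\end{equation}

\begin{lemma}\label{lem:continue}
Fix $\sK$.
There is a function $\err(h)$, with $\err(h)/h\to0$ as $h\to0$, such that for every small $h$ and every $K$ there is $r>0$ for which the following holds.
For large $n$, with probability at least $1-e^{-Kn}$ over $\bW\sim\GOE(n)$,
\begin{equation}
F_\eta(\bW)\ge H(\bmm)+\Par_\eta-E_0+\int V\,d(\mu'-\mu)-\err(h)
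\end{equation}
for all $(\sK,h)$-perturbations $\mu'$ and all $\bmm\in[-1,1]^n$ such that $\mu_{\bmm}$ is within distance $r$ of $\mu'$.
\end{lemma}

\begin{proof}[Proof for $\eta=\infty$]
We first show that the conclusion of Theorem~\ref{thm:tap} holds with $\sW_{t_0,T}$ in place of $\sT$, for any fixed $T\in(t_0,1)$.
Choose $C$ so that $\|\bW\|\le C$ with probability $1-e^{-(K+1)n}$.
For a fixed $\bmm$, reveal $\bW\bmm$ and apply Lemma~\ref{lem:walk} $k$ times in succession, always starting from $\bmm$.
All $k$ attempts fail with probability at most $e^{-ckn}$.
For large $k$, this allows a union bound over a fine grid in $[-1,1]^n$.
We pass to all $\bmm$ using $\|\bW\|\le C$ and the uniform continuity of $\sW_{t_0,T}$.
Finally, $H$ is multilinear apart from its diagonal terms, so $F_\infty(\bW)\ge H(\bmm')-\frac1n\sum_i|W_{ii}|$ for all $\bmm'\in[-1,1]^n$.
The last sum exceeds any fixed constant with probability $e^{-\Omega(n^2)}$.

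Taking $\delta=h^2$ and using uniform continuity again, it suffices to choose $T$ so that
\begin{equation}\label{eq:goal}
\sW_{t_0,T}(\mu')\ge\int_{t_0}^1\alpha(t)\,dt+\int V\,d(\mu'-\mu)-O(h^2).
\end{equation}

Let $f_t(a):=\EE_{t_0,a}[u_t]$ and $k_t(a):=\EE_{t_0,a}[u_t^2]$.
We claim that these are bounded in $C^2(\sK)$ uniformly over $t\in[t_0,1)$.
Fix $t_1\in(t_0,1)$.
For $t\le t_1$, write the expectations over Brownian paths $x+B$ using \eqref{eq:girsanov}, and differentiate in $x$.
For $t>t_1$, let $p(s,x;t,y)$ be the transition density of $X$.
It is the heat kernel times the average of \eqref{eq:girsanov} over a Brownian bridge.
So, for $x$ in a compact set and $j\le2$,
\begin{equation}
|\partial_x^jp(t_0,x;t_1,y)|\le Ce^{C|y|-\frac{y^2}{2(t_1-t_0)}}\le C'p(0,0;t_1,y),
\end{equation}
where the second inequality uses $p(0,0;t_1,y)\ge ce^{-C|y|-y^2/(2t_1)}$.
Thus, for any $\psi\ge0$ depending on the path after time $t_1$, the function $a\mapsto\EE_{t_0,a}[\psi]$ has $C^2(\sK)$ norm $O(\EE\psi)$.
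This proves the claim, since $\EE u_t\le\EE u_t^2=1$.
It also shows that $\EE_{t_0,a}[1-M_T^2]=O(1-T)$ on $\sK$.

By \eqref{eq:perturb}, $\int f_t\,d\mu'=\alpha(t)+O(h)$ and $\int k_t\,d\mu'=1+O(h)$.
Expanding the square root gives
\begin{equation}
\sW_{t_0,T}(\mu')\ge\int_{t_0}^T\alpha(t)\,dt+\int\left[\int_{t_0}^T\big(f_t+\tfrac12\alpha(t)k_t\big)\,dt\right]d(\mu'-\mu)-O(h^2),
\end{equation}
with a constant that does not depend on $T$.
By \eqref{eq:ito} and $\alpha'=-\zeta$, we have $dV(t,M_t)\simeq-(u_t+\frac12\alpha u_t^2)\,dt$.
So the function in brackets equals
\begin{equation}
V(a)-\EE_{t_0,a}\big[\Lambda(T,M_T)+\tfrac12\alpha(T)(1-M_T^2)\big]+\tfrac12\alpha(T).
\end{equation}
The middle term tends to zero uniformly on $\sK$ as $T\to1$.
The last term is constant, so it integrates to zero against $\mu'-\mu$.
Taking $T$ close to 1 gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof for $\eta<\infty$]
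By Theorem~\ref{thm:tap}, it suffices to bound $\sT(\mu')$ from below.

We first check that $\zeta$ is the unique minimizer of $\sT(\mu,\cdot)$, as a function on $[t_0,1)$.
The value $\Phi_{\zeta'}(t_0,x)$ is jointly convex in $(\zeta',x)$, and strictly so between functions $\zeta'$ that differ on $[t_0,1)$ \cite{AC15b}.
Hence $\sT(\mu,\cdot)$ is strictly convex.
Its derivative at $\zeta$ in the direction $\zeta'-\zeta$ is
\[\frac12\int_{t_0}^1(\zeta'(t)-\zeta(t))(\EE M_t^2-t)\,dt.\]
Since $\EE M_t^2=t$ on $[0,t_0]$, this is also the derivative of the Parisi functional, so it is nonnegative.
Therefore $\zeta$ is the minimizer, and $\sT(\mu)=\Par_\eta-E_0$ by \eqref{eq:split}.

Let $h':=\int a^2\,d(\mu'-\mu)\in[0,h]$.
Write $u_{\zeta'}(t,a)$ for $\partial_{xx}\Phi_{\zeta'}$ at the point where $\partial_x\Phi_{\zeta'}=a$.
This is uniformly bounded, and jointly continuous and positive for $|a|<1$.
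We have $\partial_{aa}\Lambda_{\zeta'}=-1/u_{\zeta'}$ and $\partial_t\Lambda_{\zeta'}=-\frac12(u_{\zeta'}+\zeta'(t)a^2)$.
Therefore
\begin{equation}\label{eq:danskin}
\sT(\mu',\zeta')-\sT(\mu,\zeta')=\int\Lambda_{\zeta'}(t_0,a)\,d(\mu'-\mu)-\frac12\int_{t_0}^{t_0+h'}\!\!\int u_{\zeta'}(t,a)\,d\mu'\,dt+O(h^2),
\end{equation}
because the terms containing $\zeta'(t)$ combine to $\frac12\int_{t_0}^{t_0+h'}\zeta'(t)(t-t_0-h')\,dt$.

The functions $\zeta'$ form a compact subset of $L^1$.
So, by \eqref{eq:perturb}, the right side of \eqref{eq:danskin} is $O(h)$ uniformly in $\zeta'$.
By compactness and uniqueness, the minimizers $\zeta'$ for $\mu'$ then converge to $\zeta$ on $[t_0,1)$ as $h\to0$, uniformly over $\mu'$.
Applying \eqref{eq:danskin} to such a minimizer, and using \eqref{eq:perturb} once more, gives as $h\to0$
\begin{equation}
\sT(\mu')\ge\sT(\mu)+\int\Lambda(t_0,a)\,d(\mu'-\mu)-\frac{\alpha_0h'}2-o(h)=\sT(\mu)+\int V\,d(\mu'-\mu)-o(h).\qedhere
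\end{equation}
\end{proof}

\subsection{Eigenvalues near a spectral edge}

\begin{lemma}\label{lem:edge}
Let $\bD$ be diagonal, with fixed values $d_0,\dots,d_Q$ of multiplicities $(\pi_k+o(1))n$, where $\pi_k>0$ and $\sum_k\pi_k\le1$.
Let $\bW'_S$ be a principal submatrix of $\bW'\sim\GOE(n)$ of the same size.
Define
\[\psi(\omega):=\omega+\sum_k\frac{\pi_k}{\omega+d_k},\]
and let $E_*=\psi(\omega_*)$ be its minimum over $\omega>-\min_kd_k$.
Then $\lambda_{\max}(\bW'_S-\bD)\to E_*$ in probability.
If $\omega_*+d_k\ge c_0$ for all $k$, then there is $c_1>0$, depending only on $c_0$, such that for each $x\in(0,c_1]$, with high probability at least $c_1x^{3/2}n$ eigenvalues exceed $E_*-x$.
\end{lemma}

\begin{proof}
The limiting spectral law is a free convolution with a semicircle law \cite{Pas72}.
By \cite{Bia97}, its right edge is $E_*$.
Moreover, whenever $\mathrm{Im}\,\omega>0$ and $\psi(\omega)=E$ is real, its density at $E$ is $\mathrm{Im}\,\omega/\pi$, with eigenvalue counts normalized by $n$.
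There are no outlying eigenvalues \cite{CDFF11}.

The equation $\psi'(\omega_*)=0$ says that $\sum_k\pi_k(\omega_*+d_k)^{-2}=1$.
It follows that $2\le\psi''(\omega_*)\le2/c_0$, where the lower bound is H\"older's inequality.
Also, $\psi'''$ is bounded in terms of $c_0$ on the complex disc of radius $c_0/2$ around $\omega_*$.
By Rouch\'e's theorem, for small $x>0$ the equation $\psi(\omega)=E_*-x$ has a root at distance $O(x)$ from $\omega_*+i\sqrt{2x/\psi''(\omega_*)}$.
So the density at $E_*-x$ is at least a constant times $\sqrt x$, and we integrate this bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:planting}}

The plan is as follows.
We run the procedure of Lemma~\ref{lem:walk} up to time $t_0$, reaching a point $\bmm$.
By Lemma~\ref{lem:continue}, a further small step changes the attainable free energy by the change in $H(\bmm)+\frac1n\sum_iV(m_i)$.
The Hessian of this function has its spectral edge exactly at zero, so steps in its top eigenspace cost very little.
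Such steps normally have Gaussian entries.
We rotate the eigenspace so that it contains a hidden step whose entries include rare skewed jumps, and these gain energy through $V'''$.
The gain exceeds the cost because the number of eigenvalues near the edge vanishes only with exponent $3/2$.

\subsection{Hiding a skewed vector in a subspace}

Let $\xi$ be uniform on $\{-1,\frac{1-\sqrt3}2,\frac{1+\sqrt3}2\}$, so that
\begin{equation}
\EE\xi=0,\qquad\EE\xi^2=1,\qquad\EE\xi^3=\tfrac12.
\end{equation}
Let $\xi_p$ equal $\xi$ with probability $p$, and $0$ otherwise.

\begin{definition}\label{def:source}
A \emph{$(\lambda,\rho,p)$-source} is a pair of laws $(\PP,\QQ)$ for a matrix $\bA\in\RR^{N\times\lfloor\lambda N\rfloor}$, almost surely of full rank, such that:
\begin{enumerate}
\item Under $\QQ$, the entries are independent standard Gaussians.
\item There is $C$ such that events of $\QQ$-probability at most $e^{-CN}$ have $\PP$-probability $o(1)$.
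These events may involve independent auxiliary randomness.
\item There are $p'\in[p/4,p]$ and $\sigma^2\le p/\rho$, which may depend on $N$, such that under $\PP$, with high probability, the column span of $\bA$ contains a vector
\[\by=\bv+\sigma\bg+\be.\]
Here $\|\be\|^2\le(p^2+o(1))N$, and the empirical law of the pairs $(v_i,g_i)$ is within $2$-Wasserstein distance $o(1)$ of the product of $\xi_{p'}$ and $\sN(0,1)$.
The entries of $\bv$ lie in the support of $\xi_{p'}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:sources}
Let $\kappa,\lambda\in(0,1)$ and $p\le1/5$.
\begin{enumerate}
\item An algorithm running in time $O(N^3)$ turns $\BPC(N,\lambda,\kappa)$ into a $(\lambda,\kappa^2\sqrt\lambda/2,p)$-source.
\item The spiked Wishart model with prior $\xi_p/\sqrt p$ and $\beta=\kappa/\sqrt\lambda$ is a $(\lambda,\kappa\sqrt\lambda/2,p)$-source.
\end{enumerate}
\end{lemma}

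\begin{proof}
For the first claim, multiply each entry by the absolute value of an independent standard Gaussian.
Let $\ell=3^j$ be the largest power of 3 with $\theta:=k_1\ell/N\le p$, so that $\theta\in(p/3,p]$ and $\ell=\Theta(\sqrt N)$.
Split the rows into blocks of size $\ell$, leaving fewer than $\ell$ rows over.
To each block, apply the matrix indexed by $\mathbb F_3^j$ with entries
\begin{equation}
T_{xy}:=-\frac1{\sqrt\ell}\left(\cos\frac{2\pi\langle x,y\rangle}3+\sin\frac{2\pi\langle x,y\rangle}3\right).
\end{equation}
This matrix is orthogonal.
For $y\ne0$, the entries of column $y$ of $\sqrt\ell\,\bm T$ have exactly the law of $\xi$.
Condition~1 is clear.
Condition~2 holds because the likelihood ratio is at most $2^{k_1k_2}\le2^N$.

Under $\PP$, add up the planted columns and divide by $\sqrt{k_2}$.
Before the block rotations, the result is a standard Gaussian vector, plus $\sqrt{2k_2/\pi}$ times the indicator of the planted rows, plus an error of squared norm $O(k_1)=o(N)$ in expectation.
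Now apply the rotations and multiply by $\sigma:=\sqrt{\pi\ell/(2k_2)}$.
Each planted row contributes one column of $\sqrt\ell\,\bm T$ on its block.
We have
\begin{equation}
\sigma^2=\frac{\pi\theta N}{2k_1k_2}\le\frac{2p}{\kappa^2\sqrt\lambda}
\end{equation}
for large $N$.
The numbers of planted rows in the blocks are asymptotically Poisson with mean $\theta$.
Let $\bv$ collect the contributions of the blocks that contain exactly one planted row, of nonzero index.
These form a fraction $p'+o(1)$ of all blocks, where $p':=\theta e^{-\theta}\in[p/4,p]$.
Put everything except $\bv$ and the Gaussian vector in $\be$.
By orthogonality, the blocks with several planted rows contribute $(\theta(1-e^{-\theta})+o(1))N\le(p^2+o(1))N$ to $\|\be\|^2$.
The remaining terms contribute $o(N)$.

For the second claim, write the matrix of samples as $\bA=\bm G+\sqrt{\beta/N}\,\bx\bm c^\top$, where $\bm G$ and $\bm c$ are standard Gaussian.
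Then $\bA\bm c/\|\bm c\|=\bg+(1+o(1))\sqrt{\beta\lambda}\,\bx$, and rescaling gives Condition~3 with $\sigma^2=p/(\kappa\sqrt\lambda)$.
Given $\bx$ and $\bm c$ with $\|\bx\|^2,\|\bm c\|^2\le2N$, the likelihood ratio has second moment at most $e^{4\beta N}$.
Condition~2 follows by the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Planting the skewed vector in the SK model}

\begin{proposition}\label{prop:main}
For every $\kappa_0\in(0,1)$, there are $\lambda\in(0,1)$, $p\in(0,1/5]$, $\epsilon>0$, and an algorithm running in time $O(N^4)$ with the following property.
On any $(\lambda,\kappa_0\sqrt\lambda,p)$-source, its output $\widetilde\bW$ has size $n=\Theta(N)$ and has law $\GOE(n)$ under $\QQ$.
Under $\PP$, with high probability $F_\eta(\widetilde\bW)\ge\Par_\eta+\epsilon$.
\end{proposition}

\begin{proof}
\emph{Step 1: the jump size.}
The function $\Phi_{xx}(t_0,\cdot)$ is positive and integrable, so $u(a)$ is not constant.
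By \eqref{eq:marginal}, the odd function $V'''$ is not identically zero.
Hence $V'''\ge c_*>0$ on some compact interval $J\subset(-1,1)$ with center $a_0$.
Let $C_*:=\sup_J|V''''|$.
Fix $b>0$ so small that $[a_0-3b,a_0+3b]\subseteq J$ and $C_*b\le c_*/96$.

\medskip
\emph{Step 2: the Hessian.}
Let $s\in(0,b)$ be small, and set
\begin{equation}
I_0:=[a_0,a_0+s],\qquad\tau:=s^{3/2}.
\end{equation}
In this step, constants do not depend on $s$.
Partition the rest of a large compact subinterval of $(-1,1)$ into short intervals $I_1,\dots,I_Q$.
Let $\pi_k:=\mu(I_k)$, and note that $\pi_0=\Theta(s)$.
Let $w_k$ be the $\mu$-average of $1/u$ over $I_k$.
Then $d_k:=w_k+\alpha_0$ is the $\mu$-average of $-V''$ over $I_k$.

Suppose that $S_0,\dots,S_Q\subseteq[n]$ are disjoint, with $|S_k|=(\pi_k+o(1))n$ and union $S$.
Let $\bD$ be diagonal with value $d_k$ on $S_k$, and let $\bP_0$ project to the coordinates in $S_0$.
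For $\bW'\sim\GOE(n)$, put $\bM:=\bW'_S-\bD$.
We claim that there is $c_2>0$ such that, if $s$ is small and the partition is fine enough in terms of $s$, then with high probability
\begin{equation}\label{eq:spectrum}
\lambda_{\max}(\bM)\le o(1),\qquad\#\{i:\lambda_i(\bM+\tau\bP_0)\ge c_2\tau s\}\ge c_2(\tau s)^{3/2}n.
\end{equation}

To see this, shift $\omega$ by $\alpha_0$ in Lemma~\ref{lem:edge}.
The function to be minimized for $\bM+\tau\bP_0$ becomes
\begin{equation}
\psi_\tau(\omega)=\omega-\alpha_0+\frac{\pi_0}{\omega+w_0-\tau}+\sum_{k\ge1}\frac{\pi_k}{\omega+w_k},
\end{equation}
and the one for $\bM$ is $\psi_0$.
By Jensen's inequality, $\psi_0(0)\le-\alpha_0+\int u\,d\mu=0$, which gives the first part of \eqref{eq:spectrum}.

For the second part, compare $\psi_\tau$ with
\[\bar\psi(\omega):=\omega-\alpha_0+\int\frac{d\mu(a)}{\omega+1/u(a)}.\]
By \eqref{eq:marginal}, $\bar\psi(0)=\bar\psi'(0)=0$ and $\bar\psi''(0)>0$.
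Since $u$ is bounded, all of these functions are analytic on a fixed neighborhood of $0$.
There, $\psi_\tau-\bar\psi$ is a sum of three terms:
\begin{itemize}
\item The shift by $\tau$ contributes a positive term of order $\tau s$, with derivatives $O(\tau s)$.
\item Averaging $1/u$ over $I_0$ contributes $O(s^3)$ in $C^2$ norm, because the first-order error has mean zero.
\item The region outside $I_0$ contributes at most $s^3$ in $C^2$ norm, once the partition is fine enough and covers enough of $(-1,1)$.
\end{itemize}
As $s^3$ is much smaller than $\tau s=s^{5/2}$, the convex function $\psi_\tau$ is minimized within $O(\tau s)$ of $0$.
Its minimum is at least $\psi_\tau(0)-O((\tau s)^2)=\Omega(\tau s)$.
Lemma~\ref{lem:edge} applies with $c_0$ independent of $s$, and \eqref{eq:spectrum} follows.

Now set
\begin{equation}
\lambda:=\frac{c_2(\tau s)^{3/2}}{2\pi_0}=\Theta(s^{11/4}),\qquad\rho:=\kappa_0\sqrt\lambda=\Theta(\kappa_0s^{11/8}).
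\end{equation}
Then $\tau/\rho=O(s^{1/8}/\kappa_0)$.
We may therefore fix $s$ so small that $\lambda<1$ and
\begin{equation}\label{eq:scales}
\frac\tau\rho\le\frac{c_*b}{192}.
\end{equation}
Fix the partition too, and a compact interval $\sK\subset(-1,1)$ whose interior contains $J$ and the closures of all the $I_k$.
From here on, implicit constants may depend on all of these choices, but not on $p$ or $n$.
We choose $p$ last.

\medskip
\emph{Step 3: the reduction.}
Let $\bA$ be the input, $d:=\lfloor\lambda N\rfloor$, and $n:=\lceil N/\pi_0+N^{2/3}\rceil$.
\begin{enumerate}
\item Apply Lemma~\ref{lem:walk} to a GOE matrix, starting from $\bm 0$, on the time interval $[0,t_0]$, with $\delta=p^2$.
This gives a subspace $U$ of bounded dimension, the revealed part $\bW_U$, and a vector $\bmm\in U$ with independent entries of law $\mu$.
These data do not depend on the input, so they may be supplied as random advice.
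\item For $k\ge1$, let $S_k:=\{i:m_i\in I_k\}$.
Let $S_0$ consist of the first $N$ indices with $m_i\in I_0$.
These exist with high probability; if they do not, we take $\bO=\bm I$ below.
\item Draw a fresh $\bW'\sim\GOE(n)$.
Let $\sY\subseteq\RR^S$ be the span of the top $d$ eigenvectors of $\bM+\tau\bP_0$.
Let $\sY_0\subseteq\RR^{S_0}$ be a $d$-dimensional subspace that contains $\bP_0\sY$.
\item Identify the rows of $\bA$ with $S_0$ by a uniformly random bijection.
Draw $\bO_0$ uniformly among the orthogonal maps of $\RR^{S_0}$ that take $\sY_0$ to the column span of $\bA$.
For $k\ge1$, draw independent Haar orthogonal maps $\bO_k$ of $\RR^{S_k}$.
Let $\bO:=\bO_0\oplus\dots\oplus\bO_Q\oplus\bm I$.
\item Output $\widetilde\bW:=\bW_U+\bP_U^\perp\bO\bW'\bO^\top\bP_U^\perp$.
\end{enumerate}
Under $\QQ$, the column span of $\bA$ is uniformly random.
So, given $\bW'$ and the data of the first step, $\bO_0$ is Haar distributed.
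Thus $\bO$ is conditionally independent of $\bW'$, and $\bO\bW'\bO^\top$ is again a GOE matrix independent of those data.
Hence $\widetilde\bW\sim\GOE(n)$.

In the rest of the proof we work under $\PP$, and $H$ denotes the energy for $\widetilde\bW$.
All statements hold with high probability.
Since $\bmm\in U$, Lemma~\ref{lem:walk} gives
\begin{equation}\label{eq:start}
H(\bmm)\ge E_0-p^2.
\end{equation}

\medskip
\emph{Step 4: the hidden step.}
By \eqref{eq:spectrum} and the choice of $\lambda$, every $\bz\in\sY$ satisfies $\bz^\top\bM\bz+\tau\|\bP_0\bz\|^2\ge c_2\tau s\|\bz\|^2$.
Together with $\lambda_{\max}(\bM)\le o(1)$, this gives
\begin{equation}\label{eq:cheap}
\|\bP_0\bz\|^2\ge\tfrac12c_2s\|\bz\|^2,\qquad\bz^\top\bM\bz\ge-\tau\|\bP_0\bz\|^2.
\end{equation}
In particular, $\bP_0$ maps $\sY$ bijectively to $\sY_0$.
So there is $\bz\in\sY$ such that $\widetilde\bz:=\bO\bz$ equals $b\by$ on $S_0$, where $\by$ is the vector from Definition~\ref{def:source}.
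By \eqref{eq:cheap}, $\|\widetilde\bz\|^2=O(pn)$.
The matrix $\bO$ commutes with $\bD$ and $\bP_0$.
Hence $\widetilde\bM:=(\bO\bW'\bO^\top)_S-\bD$ satisfies
\begin{equation}\label{eq:cheap2}
\widetilde\bz^\top\widetilde\bM\widetilde\bz\ge-\tau\|\bP_0\widetilde\bz\|^2.
\end{equation}

The vector $\bz$ does not depend on $\bO_1,\dots,\bO_Q$.
Given $\bz$, the restriction of $\widetilde\bz$ to each $S_k$ with $k\ge1$ is thus uniform on a sphere.
Up to an error of norm $o(\sqrt n)$, it is $\sigma_k$ times an independent standard Gaussian vector, where $\sigma_k^2=O(p)$ is determined by $\bz$.
On $S_0$, we have $\widetilde\bz=b\bv+b\sigma\bg+b\be$.

Define $\bZ\in\RR^n$ from $\widetilde\bz$ by discarding $b\be$ and the errors just mentioned, and by replacing each Gaussian entry $g$ by $\bar g:=g\,\bm 1\{|g|\le p^{-1/4}\}$.
Set $\bZ=0$ outside $S$.
Then $\|\bZ-\widetilde\bz\|^2=O(p^2n)$.
As $\|\widetilde\bM\|=O(1)$, \eqref{eq:cheap2} gives
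\begin{equation}\label{eq:cheap3}
\bZ^\top\widetilde\bM\bZ\ge-\tau\|\bP_0\bZ\|^2-O(p^{3/2}n).
\end{equation}

The random bijection and the random rotations have two further consequences.
First, the empirical law of the pairs $(m_i,Z_i)$ is within $o(1)$ of the law of the following pair $(a,Z)$.
Draw $a\sim\mu$ and, independently, $\xi_{p'}$ and $g\sim\sN(0,1)$, and set
\begin{equation}
Z:=\begin{cases}b\xi_{p'}+b\sigma\bar g&\text{if }a\in I_0,\\\sigma_k\bar g&\text{if }a\in I_k,\ k\ge1,\\0&\text{otherwise.}\end{cases}
\end{equation}
The Gaussian terms here are $O(p^{1/4})$.
So, for small $p$, we have $\bmm+\bZ\in[-1,1]^n$, and $a+Z\in J$ whenever $a\in I_0$.
The law $\mu'$ of $a+Z$ is a $(\sK,h)$-perturbation for a deterministic $h=O(p)$.

Second, $\bZ$ has mean $o(1)$ on each $S_k$ and is exchangeable there.
So $\langle\bm w,\bZ\rangle=o(n)$ for each vector $\bm w$ of norm $O(\sqrt n)$ determined by the first step of the reduction.
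This applies to $\widetilde\bW\bmm=\bW_U\bmm$ and to a rescaled orthonormal basis of $U$.
Writing $\EE_k$ for expectation given $a\in I_k$, we conclude that
\begin{align}
H(\bmm+\bZ)-H(\bmm)
&=\frac{\bZ^\top\widetilde\bM\bZ+\bZ^\top\bD\bZ}{2n}+o(1)\nonumber\\
&\ge\frac12\sum_k\pi_kd_k\,\EE_kZ^2-\frac{\pi_0\tau b^2p}{\rho}-O(p^{3/2}).\label{eq:energy}
\end{align}
The last line uses \eqref{eq:cheap3} and $\EE_0Z^2\le b^2(p+p/\rho)\le2b^2p/\rho$.

\medskip
\emph{Step 5: the gain.}
Given $a\in I_k$, the variable $Z$ is centered and independent of $a$, and $\EE_kV''(a)=-d_k$.
For $k\ge1$, we have $\EE_kZ^3=0$ and $\EE_kZ^4=O(p^2)$.
For $k=0$, since $\EE\xi^4=3/2$,
\begin{equation}
\EE_0Z^3=\tfrac12b^3p'\ge\tfrac18b^3p,\qquad\EE_0Z^4\le2b^4p+O(p^2).
\end{equation}
Taylor's theorem and the choice of $b$ give
\begin{align}
\int V\,d(\mu'-\mu)
&\ge-\frac12\sum_k\pi_kd_k\,\EE_kZ^2+\pi_0\left(\frac{c_*b^3p}{48}-\frac{C_*b^4p}{12}\right)-O(p^2)\nonumber\\
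&\ge-\frac12\sum_k\pi_kd_k\,\EE_kZ^2+\frac{\pi_0c_*b^3p}{96}-O(p^2).\label{eq:value}
\end{align}
When we add \eqref{eq:energy} and \eqref{eq:value}, the quadratic terms cancel.
Using \eqref{eq:scales} and \eqref{eq:start}, we find
\begin{equation}\label{eq:gain}
H(\bmm+\bZ)+\int V\,d(\mu'-\mu)\ge E_0+\frac{\pi_0c_*b^3}{192}\,p-O(p^{3/2}).
\end{equation}

Under $\QQ$, the matrix $\widetilde\bW$ is a GOE matrix, so it satisfies the conclusion of Lemma~\ref{lem:continue} with probability at least $1-e^{-Kn}$, for any $K$ we like.
By Condition~2 of Definition~\ref{def:source}, it also does so with high probability under $\PP$.
That conclusion holds for all vectors and perturbations at once, so we may apply it to $\bmm+\bZ$ and $\mu'$.
With \eqref{eq:gain}, it gives
\begin{equation}
F_\eta(\widetilde\bW)\ge\Par_\eta+\frac{\pi_0c_*b^3}{192}\,p-O(p^{3/2})-\err(h).
\end{equation}
Since $h=O(p)$, the right side exceeds $\Par_\eta$ by a positive constant once $p$ is fixed small enough.
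\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:planting}]
Apply Proposition~\ref{prop:main} with $\kappa_0=\kappa^2/2$, and precede its algorithm by the one in the first part of Lemma~\ref{lem:sources}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Suppose that, for some $C\ge4$ and every $\epsilon>0$, a certifier running in time $O(n^C)$ certifies $\Par_\eta+\epsilon$.
For each $j\ge2$, let $\lambda_j$ and $\epsilon_j$ be given by Theorem~\ref{thm:planting} with $\kappa=1/j$.
Run the certifier for the value $\Par_\eta+\epsilon_j/3$ on the output of the reduction.
Answer ``planted'' if it returns more than $\Par_\eta+\epsilon_j/2$.
Under $\QQ$, this happens with probability $o(1)$.
Under $\PP$, it happens with high probability, because the certifier's output is always at least $F_\eta(\bW)$.

Choose increasing integers $N_j$ such that, for all $N\ge N_j$, this test errs with probability at most $1/j$, it runs in time at most $N^{C+1}$, and $\lambda_j\ge N^{-1/2}$.
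For $N_j\le N<N_{j+1}$, use the $j$th test on $\BPC(N,\lambda_j,1/j)$.
This is a polynomial-time test for a sequence of parameters with $k_1=o(\sqrt N)$ and $k_2=o(\sqrt d)$, which contradicts Conjecture~\ref{conj:bpc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Apply Proposition~\ref{prop:main} with $\kappa_0=\kappa/2$ to the source in the second part of Lemma~\ref{lem:sources}.
This gives a fixed $\epsilon'>0$.
As above, any polynomial-time certifier for the value $\Par_\eta+\epsilon'/3$ would yield a polynomial-time test for that Wishart model.
\end{proof}

\begin{remark}
The proof compares the cost $\tau$ of moving in a subspace of relative dimension $\lambda$ with the fraction $\rho$ of the variance that the source places in jumps.
Our parameters have $\tau\asymp\lambda^{6/11}$ and $\rho\asymp\kappa^2\lambda^{1/2}$, so a small $\lambda$ compensates for any $\kappa$.
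This is where unbalanced bipartite graphs are needed.
Deleting columns from an ordinary planted clique instance gives only $\rho\asymp\kappa^2\lambda$, and we do not know whether Theorem~\ref{thm:cert} follows from the ordinary planted clique conjecture.
\end{remark}

\begin{remark}
For each fixed $\kappa$, planted cliques of this size can be found in polynomial time, with an exponent that grows as $\kappa\to0$ \cite{AKS98}.
This is why $\epsilon$ depends on $C$ in Theorem~\ref{thm:cert} but not in Theorem~\ref{thm:uniform}.
It remains open to reach the spectral bound from either assumption, and to treat $\eta\le1$, where Theorem~\ref{thm:frsb} has no analogue.
\end{remark}

\begin{thebibliography}{GJJPR20}

\bibitem[AC15a]{AC15a} A.~Auffinger and W.-K.~Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields}, 2015.

\bibitem[AC15b]{AC15b} A.~Auffinger and W.-K.~Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.}, 2015.

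\bibitem[AC17]{AC17} A.~Auffinger and W.-K.~Chen. Parisi formula for the ground state energy in the mixed $p$-spin model. \emph{Ann. Probab.}, 2017.

\bibitem[AKS98]{AKS98} N.~Alon, M.~Krivelevich, and B.~Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures Algorithms}, 1998.

\bibitem[BB20]{BB20} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. In \emph{COLT}, 2020.

\bibitem[Bia97]{Bia97} P.~Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.}, 1997.

\bibitem[BJ23]{BJ23} G.~Bresler and T.~Jiang. Detection-recovery and detection-refutation gaps via reductions from planted clique. In \emph{COLT}, 2023.

\bibitem[BKW20]{BKW20} A.~S.~Bandeira, D.~Kunisky, and A.~S.~Wein. Computational hardness of certifying bounds on constrained PCA problems. In \emph{ITCS}, 2020.

\bibitem[BR13]{BR13} Q.~Berthet and P.~Rigollet. Complexity theoretic lower bounds for sparse principal component detection. In \emph{COLT}, 2013.

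\bibitem[CDFF11]{CDFF11} M.~Capitaine, C.~Donati-Martin, D.~F\'eral, and M.~F\'evrier. Free convolution with a semicircular distribution and eigenvalues of spiked deformations of Wigner matrices. \emph{Electron. J. Probab.}, 2011.

\bibitem[Che26]{Che26} H.-B.~Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032, 2026.

\bibitem[CHL18]{CHL18} W.-K.~Chen, M.~Handschy, and G.~Lerman. On the energy landscape of the mixed even $p$-spin model. \emph{Probab. Theory Related Fields}, 2018.

\bibitem[CPS23]{CPS23} W.-K.~Chen, D.~Panchenko, and E.~Subag. Generalized TAP free energy. \emph{Comm. Pure Appl. Math.}, 2023.

\bibitem[EMS21]{EMS21} A.~El~Alaoui, A.~Montanari, and M.~Sellke. Optimization of mean-field spin glasses. \emph{Ann. Probab.}, 2021.

\bibitem[GJJPR20]{GJJPR20} M.~Ghosh, F.~G.~Jeronimo, C.~Jones, A.~Potechin, and G.~Rajendran. Sum-of-squares lower bounds for Sherrington-Kirkpatrick via planted affine planes. In \emph{FOCS}, 2020.

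\bibitem[GKK24]{GKK24} A.~Galanis, A.~Kalavasis, and A.~V.~Kandiros. On sampling from Ising models with spectral constraints. arXiv:2407.07645, 2024.

\bibitem[JKR19]{JKR19} V.~Jain, F.~Koehler, and A.~Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective. In \emph{STOC}, 2019.

\bibitem[JSS25]{JSS25} D.~Jekel, J.~S.~Sandhu, and J.~Shi. Potential Hessian ascent: the Sherrington-Kirkpatrick model. In \emph{SODA}, 2025.

\bibitem[KB21]{KB21} D.~Kunisky and A.~S.~Bandeira. A tight degree 4 sum-of-squares lower bound for the Sherrington-Kirkpatrick Hamiltonian. \emph{Math. Program.}, 2021.

\bibitem[Kun24]{Kun24} D.~Kunisky. Optimality of Glauber dynamics for general-purpose Ising model sampling and free energy approximation. In \emph{SODA}, 2024.

\bibitem[Lop26]{Lop26} P.~Lopatto. Full replica symmetry breaking in the Sherrington-Kirkpatrick model. arXiv:2607.11756, 2026.

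\bibitem[Mon19]{Mon19} A.~Montanari. Optimization of the Sherrington-Kirkpatrick Hamiltonian. In \emph{FOCS}, 2019.

\bibitem[MRX20]{MRX20} S.~Mohanty, P.~Raghavendra, and J.~Xu. Lifting sum-of-squares lower bounds: degree-2 to degree-4. In \emph{STOC}, 2020.

\bibitem[Ope26]{Ope26} OpenAI. Full support of the zero-temperature Sherrington-Kirkpatrick order parameter. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Pas72]{Pas72} L.~A.~Pastur. On the spectrum of random matrices. \emph{Theoret. and Math. Phys.}, 1972.

\bibitem[Sub21]{Sub21} E.~Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.}, 2021.

\bibitem[Tal06]{Tal06} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.}, 2006.

\bibitem[WBP16]{WBP16} T.~Wang, Q.~Berthet, and Y.~Plan. Average-case hardness of RIP certification. In \emph{NeurIPS}, 2016.

\end{thebibliography}

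\end{document}
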